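\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cR{\mathcal{R}}
\def\sh{\mathsf{h}}
\def\normal{\mathsf{N}}
\def\eps{\varepsilon}
\def\Var{\mathrm{Var}}
\def\Cov{\mathrm{Cov}}
\def\He{\mathrm{He}}
\def\op{\mathrm{op}}
\def\ub{\bar u}
\def\ut{\tilde u}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{A cavity inequality for slow modes,\\ and posterior sampling in $\Z_2$-synchronization\\ on every graph of logarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
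\maketitle

\begin{abstract}
Local convexity of the TAP free energy has led to efficient samplers for the Sherrington--Kirkpatrick model and the $\Z_2$-synchronization posterior. These samplers are specific to the complete graph. We show that tractability does not depend on the geometry of the measurements. Take any graph with $n$ vertices and degrees at most $D$, where $D\ge C\log n$, and measure each edge at signal-to-noise ratio $\lambda^2/D$. For every $\lambda$, and with arbitrarily weak but fixed side information, annealed Glauber dynamics samples the posterior in total variation in polynomial time. The same holds for general variance profiles. The main tool is a \emph{cavity inequality for slow modes}, which turns qualitative overlap concentration and the stability of state evolution into a polynomial rate of relaxation. It requires neither an accurate approximation of the posterior mean nor a bound on the operator norm of the posterior covariance.
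\end{abstract}

\section{Introduction}

Many high-dimensional posteriors are frustrated spin systems which lie outside the reach of worst-case criteria for rapid mixing. In several such models, approximate message passing (AMP) nonetheless computes the posterior mean to leading order. It is natural to ask whether the entire posterior is then tractable, and which features of the model are responsible.

A successful approach goes through the TAP free energy. Celentano, Fan, and Mei \cite{CFM23} and Celentano \cite{Cel24} proved that in $\Z_2$-synchronization this function is strongly convex near the late iterates of AMP. In the presence of side information, the result of \cite{Cel24} holds at every signal strength. Local convexity allows one to compute the posterior mean stably and accurately, and a localization scheme then converts means into samples \cite{AMS22,LSS26,Li26}.

This approach uses the complete graph in two ways. The Gaussian comparison behind local convexity is formulated for GOE noise. More seriously, sampling in total variation by this route calls for a proposal whose \emph{total} error over the $n$ coordinates is at most logarithmic. On a graph of degree $D$, one expects the TAP equations to have squared error of order $1/D$ at each vertex, and hence total error $n/D$. Measurement graphs in applications, such as sensor networks and banded designs, have small degree and many short cycles, and they need not expand.

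In this paper we prove that the posterior can be sampled on all graphs of at least logarithmic degree, in the same range of parameters as the side-information theorem of \cite{Cel24}. We apply the cavity method to a dynamical quantity: the part of the variance of one spin which survives $T$ steps of a Markov chain. Removing the spin bounds this quantity by the same quantities at its neighbors, at the price of a constant factor in $T$. The bound is a strict contraction. Iterating it gives errors which are polynomially small in $T$, although the mean-field estimates which enter each step are only accurate to a small constant.

Section \ref{sec:background} defines the model and the algorithm, and Sections \ref{sec:overview} and \ref{sec:lit} summarize our results and earlier work. The cavity inequality is stated in Section \ref{sec:cavity}. The sampling theorem is stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}. The appendices prove the cavity inequality and the static estimates on which it relies.

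\subsection{Background on $\Z_2$-synchronization on a graph}
\label{sec:background}

Fix constants $\Lambda\ge1$ and $0<\gamma\le\Lambda$. A \emph{design} consists of a finite set $V$, a symmetric matrix $(s_{ij})_{i,j\in V}$ with zero diagonal, and a vector $(\gamma_i)_{i\in V}$. Let $\cD(n,\eta)$ be the class of designs with
\begin{equation}\label{eq:class}
|V|\le n,\qquad 0\le s_{ij}\le\eta,\qquad \gamma_i\ge\gamma,\qquad \gamma_i+\sum_j s_{ij}\le\Lambda .
\end{equation}
The signal $x$ is uniform on $\{\pm1\}^V$, and the data are
\begin{equation}
Y_{ij}=s_{ij}x_ix_j+\sqrt{s_{ij}}\,W_{ij},\qquad y_i=\gamma_ix_i+\sqrt{\gamma_i}\,g_i,
\end{equation}
where $(W_{ij}=W_{ji})_{i<j}$ and $(g_i)$ are independent standard Gaussians. The posterior is
\begin{equation}\label{eq:posterior}
\mu(\sigma)=\frac1Z\exp\Big(\sum_{i<j}Y_{ij}\sigma_i\sigma_j+\sum_iy_i\sigma_i\Big).
\end{equation}
The model with side information in \cite{Cel24} has $s_{ij}=\lambda^2/n$ and $\gamma_i=\gamma$. A graph with degrees at most $D$ corresponds to $s_{ij}=(\lambda^2/D)\mathbf 1_{i\sim j}$, $\eta=\lambda^2/D$, and $\Lambda\ge\gamma+\lambda^2$.

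The class $\cD(n,\eta)$ is closed under two operations. \emph{Deleting} $A\subset V$ discards all data involving $A$. \emph{Pinning} $A$ reveals $x_A$. This gives a design on $V\setminus A$ with side information $y_i+\sum_{j\in A}Y_{ij}x_j$, of strength $\gamma_i+\sum_{j\in A}s_{ij}$. We use throughout the Nishimori identity: given the data, $x$ is a sample from $\mu$. In particular, conditioning $\mu$ on some coordinates of a sample from $\mu$ has the same law as pinning.

A step of \emph{Glauber dynamics} resamples a uniformly chosen spin from its conditional law. We write $\cE_\mu(f)=\sum_i\mu\big(\Var_\mu(f\mid\sigma_{V\setminus i})\big)$ for the Dirichlet form. To define the sampler, number the vertices arbitrarily, and let $\mu_k$ be the posterior after deleting all but the first $k$.

\medskip\noindent\textbf{Annealed Glauber dynamics.} For $k=1,\dots,|V|$, extend the current configuration $(\sigma_1,\dots,\sigma_{k-1})$ by drawing $\sigma_k$ from its conditional law under $\mu_k$, and then run $t$ steps of Glauber dynamics for $\mu_k$. Denote by $\mu^{\rm alg}_t$ the law of the final configuration given the data.

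\subsection{Overview of results}
\label{sec:overview}

\begin{enumerate}
\item We prove the cavity inequality for slow modes (Theorem \ref{thm:cavity}). It concerns an arbitrary measure on the cube to which one spin is attached by Gaussian measurements.

\item We prove that local overlaps concentrate around state evolution on every design, with failure probability exponentially small in $1/\eta$ (Proposition \ref{prop:se}). The exponential rate comes from a comparison of R\'enyi and Shannon entropies at two signal-to-noise ratios.

\item We deduce that if $\eta\le c/\log n$, the posterior satisfies a weak Poincar\'e inequality with polynomial constant (Theorem \ref{thm:main}). Annealed Glauber dynamics therefore samples it in total variation in polynomial time, and $Z$ can be approximated in polynomial time. Here $\Lambda$ may be arbitrarily large and $\gamma$ arbitrarily small. There is no assumption of regularity, expansion, girth, or randomness on the graph.
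\end{enumerate}

\subsection{Related literature}
\label{sec:lit}

For the Sherrington--Kirkpatrick model at $\beta<1$, Wasserstein sampling is due to \cite{AMS22,Cel24}. Sampling in total variation was obtained recently in \cite{LSS26,HLY26,DHMR26}, and a spectral gap in \cite{Ope26}. For $\Z_2$-synchronization on the complete graph, \cite{MW23} gave a Wasserstein sampler for large $\lambda$. Glauber dynamics was analyzed with strong side information in \cite{BER26}, and within a phase for large $\lambda$ in \cite{PS26}. The closest result to ours is that of Li \cite{Li26}, who samples in total variation for every $\lambda>1$ using TAP proposals. That theorem needs no side information, but it is restricted to the complete graph. On random regular graphs, \cite{GSZ26} analyzes annealing in the non-reconstruction regime.

Work on synchronization on other graphs has mostly concerned estimation. See \cite{AB20} for impossibility results on general graphs, \cite{AMM18,AM21} for grids and amenable graphs, \cite{YP22} for locally tree-like graphs, and \cite{GKKZ22,PKK23} for dense inhomogeneous profiles. We know of no earlier sampler covering all signal strengths on arbitrary graphs of logarithmic, or even polynomially large, degree.

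Several ingredients are borrowed. The analysis of annealing through weak Poincar\'e inequalities follows \cite{HMRW25}, and the reduction to a weakly interacting system by successive pinning is a localization scheme in the sense of \cite{CE22}. Resolvent norms go back to \cite{KV86}, and $H^{-1}$ norms of coordinate functions appear in the study of log-concave measures \cite{BK20}. The static cavity method is developed in \cite{Tal11}, and the pinning argument in Lemma \ref{lem:converse} is from \cite{Mon08}. Lemma \ref{lem:renyi} is proved by Gross's argument \cite{Gro75} and is close in spirit to \cite{LvHV20,Sam20}. Finally, our contraction factor is the inhomogeneous form of the bound $\lambda^2(1-q_\infty)<1$, which underlies local convexity in \cite{CFM23,Cel24}.

\subsection{Notation}

We assume $n\ge2$. Constants $C,c>0$ may change from line to line, and depend only on $\gamma,\Lambda$ unless stated otherwise. We write $\nu(g)$ for the mean of $g$ under $\nu$, and $|\cdot|$ for the Euclidean norm of a vector, matrix, or tensor. For $G\sim\normal(0,1)$, let
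\[
\psi(t)=\E\tanh(t+\sqrt t\,G)=\E\tanh^2(t+\sqrt t\,G),\qquad \sh(t)=\E\log\big(1+e^{-2(t+\sqrt t\,G)}\big).
\]
A uniform sign observed at signal-to-noise ratio $t$ has Bayes risk $1-\psi(t)$ and conditional entropy $\sh(t)$. The function $\psi$ is increasing and concave \cite[Lemma 6.1]{DAM17}, with $\psi(0)=0$ and $\psi'(0)=1$. Also $\sh'=-(1-\psi)/2$ \cite{GSV05}, so $\sh$ is decreasing, convex, and Lipschitz. Comparison with the best linear estimator gives
\begin{equation}\label{eq:linear}
1-\psi(t)\le\frac1{1+t}\le\frac{\psi(t)}t .
\end{equation}

\section{The cavity inequality for slow modes}
\label{sec:cavity}

Fix $\eps\in(0,1/2]$ and a probability measure $\nu$ on $\{\pm1\}^V$. Let $\sigma\sim\nu$, and let $S\subset V$ contain each vertex independently with probability $\eps$, independently of $\sigma$. Write $\E_\nu$ for expectation over $(\sigma,S)$. A \emph{test function} is a function $F$ of $(S,\sigma_S)$ with values in a Euclidean space. For $T>0$, put
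\begin{equation}
\partial F=F-\E[F\mid\sigma],\qquad \|F\|_{\nu,T}^2=\E_\nu|F|^2+T\,\E_\nu|\partial F|^2 .
\end{equation}
The operator $\partial$ averages only over $S$ and does not depend on $\nu$. Thus $\|F\|^2_{\nu,T}$ is \emph{linear} in $\nu$. The \emph{slow variance} of a function $g(\sigma)$ is
\begin{equation}
N^T_\nu(g)=\sup\Big\{\big(\E_\nu\<g-\nu(g),F\>\big)^2:\ \|F\|_{\nu,T}\le1\Big\}.
\end{equation}
It is non-increasing in $T$ and at most the variance of $g$.

For $A\subset V$, let $\nu_A$ denote the random measure $\nu(\,\cdot\mid\sigma_A)$. Its slow variances are the same whether it is viewed on $\{\pm1\}^V$ or on $\{\pm1\}^{V\setminus A}$, because averaging $F$ over $S\cap A$ preserves covariances and does not increase the norm.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item There is a linear map $\cR$ with $\E_\nu\<g-\nu(g),F\>=\<\cR g,F\>_{\nu,T}$ for all $F$. It satisfies $N_\nu^T(g)=\|\cR g\|_{\nu,T}^2$, $\E_\nu\cR g=0$, and $\sup|\cR g|\le2\sup|g|$. Moreover, $N_\nu^T(g)$ is the sum of the slow variances of the coordinates of $g$.
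\item Suppose $g$ depends only on $\sigma_{k_1},\dots,\sigma_{k_r}$ and $|g|\le B$. Then, with $A_j=\{k_1,\dots,k_{j-1}\}$,
\[
N^T_\nu(g)\le B^2r\sum_{j=1}^r\E_\nu N^T_{\nu_{A_j}}(\sigma_{k_j}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the Markov operator $PF=\E_\nu[\,\E[F\mid\sigma]\mid S,\sigma_S]$. Then $\|F\|^2_{\nu,T}=\E_\nu\<F,(1+T-TP)F\>$, so
\begin{equation}\label{eq:resolvent}
\cR g=\sum_{j\ge0}\frac{T^j}{(1+T)^{j+1}}\,P^j\,\E_\nu[g-\nu(g)\mid S,\sigma_S].
\end{equation}
This gives (i). For (ii), use the martingale decomposition $g-\nu(g)=\sum_j\Delta_j\cdot(\sigma_{k_j}-\nu_{A_j}(\sigma_{k_j}))$, where $\Delta_j$ is a function of $\sigma_{A_j}$ with $|\Delta_j|\le B$. Conditioning on $\sigma_{A_j}$, the $j$th term contributes at most $B\,\E_\nu[N^T_{\nu_{A_j}}(\sigma_{k_j})^{1/2}\|F\|_{\nu_{A_j},T}]$ to the covariance with $F$. By linearity, $\E_\nu\|F\|^2_{\nu_{A_j},T}=\|F\|^2_{\nu,T}$. Now apply Cauchy--Schwarz.
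\end{proof}

Formula \eqref{eq:resolvent} explains the name. Consider the stationary Markov chain which keeps the spins in $S$ and resamples all the others. Then $N_\nu^T(g)$ is the autocovariance of $g$ after a geometric number of steps with mean $1+T$.

\subsection{The cavity inequality: the general case}

Let $\nu$ now be a \emph{random} probability measure on $\{\pm1\}^V$. Fix $\gamma_0>0$ and $s_k\ge0$ with $\gamma_0+\sum_{k\in V}s_k\le\Lambda$. Given $\nu$, draw $x\sim\nu$ and an independent uniform sign $x_0$, and observe independently $y\sim\normal(\gamma_0x_0,\gamma_0)$ and $Y_k\sim\normal(s_kx_0x_k,s_k)$. The posterior on $\{\pm1\}^{\{0\}\cup V}$ is
\[
\mu(\sigma_0,\sigma)\propto\nu(\sigma)\exp\Big(\sigma_0\Big(y+\sum_kY_k\sigma_k\Big)\Big).
\]
Let $u=(\sqrt{s_k}\,\sigma_k)_{k\in V}$, $\ub=\nu(u)$, and $\ut=u-\ub$. For $A\subset V$, define
\begin{equation}
R_A=\nu_A^{\otimes2}\big(|\<\ut,\ut'\>|\big),
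\end{equation}
where $\ut,\ut'$ correspond to two independent samples from $\nu_A$. Both are centered at the mean under $\nu$, not under $\nu_A$.

\begin{theorem}[Cavity inequality for slow modes]\label{thm:cavity}
For every $\omega>0$ there exist $\theta>0$ and $K,L,C\ge2$, depending only on $\omega$ and $\Lambda$, such that for all $\eps\in(0,1/2]$, $\Gamma\in(0,\Lambda]$, and $T>0$,
\begin{equation}\label{eq:cavity}
\E N^T_\mu(\sigma_0)\le\frac{\psi(\Gamma)}{\Gamma}\sum_ks_k\,\E N_\nu^{T/L}(\sigma_k)+\omega a+C\Big(\sqrt p+\frac1T\Big).
\end{equation}
Here, with maxima taken over deterministic sets $A\subset V$,
\[
a=\max_{A,k}\E N^{T/L}_{\nu_A}(\sigma_k),\qquad
p=\P(R_S>\theta)+\max_{|A|\le K}\P(R_A>\theta)+\P\big(\gamma_0+|\ub|^2<\Gamma-\theta\big).
\]
\end{theorem}

\noindent The proof is in Appendix \ref{app:cavity}.

The first term in \eqref{eq:cavity} is the linear response of the new spin to its neighbors. The second term collects all nonlinear corrections. The point of the theorem is that this term is a small multiple of $a$, and not merely small. The accuracy $\theta$ demanded of the overlaps therefore stays fixed however small the slow variance has become. Only the failure probability $p$ limits how long the inequality can be iterated.

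\subsection{The cavity inequality in $\Z_2$-synchronization}

The state evolution equations of a design are
\begin{equation}\label{eq:se}
q_i=\psi(\Gamma_i),\qquad\Gamma_i=\gamma_i+\sum_js_{ij}q_j,\qquad i\in V.
\end{equation}
Call $A\subset V$ \emph{$\theta$-light} if $\sum_{j\in A}s_{ij}\le\theta$ for every $i$.

\begin{proposition}[State evolution]\label{prop:se}
Consider a design in $\cD(n,\eta)$ and $\theta\in(0,1]$.
\begin{enumerate}[(i)]
\item Equations \eqref{eq:se} have a unique solution $q\in[\psi(\gamma),1]^V$. Deleting or pinning a $\theta$-light set, or multiplying all $s_{ij}$ and $\gamma_i$ by $1+\theta$, changes each remaining $q_i$ and $\Gamma_i$ by at most $C\theta$.
\item There are $C,c>0$, depending also on $\theta$, with the following property. Suppose $\eta\log n\le c$, and let $w_i\in[0,\eta]$ be deterministic with $\sum_iw_i\le\Lambda$. Then two independent samples $\sigma,\sigma'$ from $\mu$ satisfy
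\[
\P\Big(\Big|\sum_iw_i(\sigma_i\sigma_i'-q_i)\Big|>\theta\Big)\le Ce^{-c/\eta}.
\]
\end{enumerate}
\end{proposition}

\noindent We prove Proposition \ref{prop:se} in Appendix \ref{app:static}. It shows that $p$ is exponentially small when $\nu$ is the posterior with a vertex $v$ deleted. The linear term in \eqref{eq:cavity} contracts once slow variances are measured in units of $q$, since
\begin{equation}\label{eq:contract}
\frac{\psi(\Gamma_v)}{\Gamma_v}\sum_ks_{vk}q_k=q_v\Big(1-\frac{\gamma_v}{\Gamma_v}\Big)\le q_v\Big(1-\frac\gamma\Lambda\Big).
\end{equation}
This leads to the following corollary, proved in Appendix \ref{app:cor}.

\begin{corollary}[Decay of the slow variance]\label{cor:decay}
There exist $\eps\in(0,1/2]$ and $\alpha,c,C>0$, depending only on $\gamma,\Lambda$, such that if $\eta\log n\le c$, then for every design in $\cD(n,\eta)$, every vertex $v$, and every $T\ge1$,
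\[
\E N_\mu^T(\sigma_v)\le C\big(T^{-\alpha}+e^{-c/\eta}\big).
\]
\end{corollary}

\section{Sampling from the posterior}
\label{sec:main}

We now state our main result. Running times count operations on real numbers.

\begin{theorem}[Posterior sampling]\label{thm:main}
For all $\Lambda\ge1$ and $\gamma\in(0,\Lambda]$ there exist $c,C>0$ such that the following hold whenever $n\ge2$, $\delta\in(0,1/2]$, and
\[
\eta\le\frac c{\log(n/\delta)},
\]
for every design in $\cD(n,\eta)$.
\begin{enumerate}[(i)]
\item The posterior satisfies the weak Poincar\'e inequality
\[
\E\sup_{|f|\le1}\Big\{\Var_\mu(f)-(n/\delta)^C\,\cE_\mu(f)\Big\}\le\delta .
\]
\item For every $t\ge(n/\delta)^C$, annealed Glauber dynamics satisfies $\E\|\mu_t^{\rm alg}-\mu\|_{\rm TV}\le\delta$.
\item A randomized algorithm running in time $(n/\delta)^C$ computes $\log Z$ to additive error $\delta$, with probability at least $1-\delta$ over the data and its own randomness.
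\end{enumerate}
\end{theorem}

In particular, fix $\lambda,\gamma,b>0$. On every graph with degrees at most $D$, where $D\ge C(\lambda,\gamma,b)\log n$, the posterior with edge signal-to-noise ratio $\lambda^2/D$ can be sampled to total variation error $n^{-b}$ in polynomial time.

\begin{remark}
On a $D$-regular graph, the Gaussian side information can be replaced by revealing each label independently with a small constant probability. With high probability, pinning the revealed vertices gives every other vertex side information of constant strength, and the resulting design satisfies \eqref{eq:class}.
\end{remark}

\begin{remark}
The exponent $C$ is large, and we have not tried to control it. The theorem leaves open constant degree and the case $\gamma=0$. Logarithmic degree is used to make failures of local overlap concentration polynomially rare. Side information supplies the margin in \eqref{eq:contract}. Without it, the annealing path would cross a critical point.
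\end{remark}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proofs}

Fix $\eps,\alpha$ as in Corollary \ref{cor:decay}. We first show that pinning an $\eps$-fraction of the spins loses at most a polynomial factor of the variance of any bounded function. After a bounded number of such rounds, the remaining interaction is weak enough for a spectral criterion. This proves (i), from which (ii) and (iii) follow.

\subsection{Reduction from functions to single spins}

Let $\bar N=\sup_{|f|\le1}N_\mu^T(f)\le1$. Apply Lemma \ref{lem:basic}(ii) to all the vertices, and Corollary \ref{cor:decay} to the pinned designs which appear there. This gives $\E\bar N\le Cn^2(T^{-\alpha}+e^{-c/\eta})$.

Given $f$ with $|f|\le1$, let $F=\E_\mu[f\mid S,\sigma_S]$ and $\mathcal V=\E_\mu(f-F)^2$. Conditional expectation minimizes mean squared error, so $\E_\mu(\partial F)^2\le\mathcal V$. Hence
\[
\Var_\mu(f)-\mathcal V=\Cov_\mu(f,F)\le\sqrt{\bar N(1+T\mathcal V)}\le2\sqrt{\bar N}+T\mathcal V .
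\]
We have shown that, simultaneously for all $|f|\le1$,
\begin{equation}\label{eq:round}
\Var_\mu(f)\le(1+T)\,\E_\mu\Var_{\mu_S}(f)+\xi,\qquad \E\xi\le Cn\big(T^{-\alpha}+e^{-c/\eta}\big)^{1/2},
\end{equation}
where $\xi=2\sqrt{\bar N}$ depends only on the data.

\subsection{Reduction to a weakly interacting system}

Let $j_0$ be a constant to be chosen. Apply \eqref{eq:round} successively $j_0$ times, with independent sets $S_1,\dots,S_{j_0}$ and parameters $T_1,\dots,T_{j_0}$. This is legitimate because each pinned design lies in $\cD(n,\eta)$. With $A=S_1\cup\dots\cup S_{j_0}$, we obtain
\begin{equation}\label{eq:rounds}
\Var_\mu(f)\le\prod_{j\le j_0}(1+T_j)\cdot\E_\mu\Var_{\mu_A}(f)+\sum_{j\le j_0}\xi_j\prod_{i<j}(1+T_i).
\end{equation}
Here $\xi_j$ is the remainder from round $j$, averaged over the earlier pinnings. It depends only on the data and obeys the bound in \eqref{eq:round} with $T=T_j$.

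Take $T_j=(n/\delta)^{b_j}$, where each constant $b_j$ is large compared with the preceding ones. If the constant $c$ in Theorem \ref{thm:main} is small enough, the exponential term in \eqref{eq:round} is at most $T_j^{-\alpha}$ for every $j$. The last sum in \eqref{eq:rounds} then has expectation at most $\delta/2$.

\subsection{Analysis of the weakly interacting system}

We use two known results.
\begin{enumerate}[(a)]
\item \cite[Theorem 1]{EKZ22}: If $\nu(\sigma)\propto\exp(\frac12\<\sigma,J\sigma\>+\<h,\sigma\>)$ with $0\preceq J\prec I$, then $(1-\|J\|_\op)\Var_\nu(f)\le\cE_\nu(f)$ for all $f$.
\item \cite[Theorem 1.1]{BvH16}: Consider a symmetric matrix of size at most $n$ with independent centered Gaussian entries. If their variances are at most $\eta$ and have row sums at most $b$, then its expected operator norm is at most $C_0(\sqrt b+\sqrt{\eta\log n})$, with $C_0$ universal.
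\end{enumerate}

Each vertex belongs to $U=V\setminus A$ independently with probability $(1-\eps)^{j_0}$. Let $b=2\Lambda(1-\eps)^{j_0}$. By a Chernoff bound, $U$ is $b$-light except with probability $ne^{-c/\eta}$. In that case the matrix $(s_{ij}x_ix_j)_{i,j\in U}$ has norm at most $b$. Choose $j_0$ so that $b+C_0\sqrt b\le1/8$.

The norm of the noise matrix is a $\sqrt{2\eta}$-Lipschitz function of $(W_{ij})_{i<j}$. By (b) and Gaussian concentration, $\|Y_{U\times U}\|_\op\le1/4$ except with probability $2ne^{-c/\eta}\le\delta/2$. On this event, (a) with $J=Y_{U\times U}+I/4$ gives $\Var_{\mu_A}(f)\le2\cE_{\mu_A}(f)$ for every value of $\sigma_A$. Off this event, we bound the variance by $1$.

Averaging $\cE_{\mu_A}(f)$ over $\sigma_A$ gives the terms of $\cE_\mu(f)$ indexed by $U$. Substituting into \eqref{eq:rounds} proves Theorem \ref{thm:main}(i).

\subsection{Analysis of the algorithm}

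Let $h_k=y_k+\sum_{j<k}Y_{kj}\sigma_j$, $B_k=\mu_{k-1}(\cosh h_k)$, and $f_k=1/\cosh h_k$. Condition on $x$ and on the data which define $\mu_{k-1}$. For fixed $\sigma$, the field $h_k$ is then Gaussian, with absolute mean and variance at most $\Lambda$. Hence $\E B_k^2\le e^{4\Lambda}$.

Suppose stage $k$ starts from an exact sample of $\mu_{k-1}$. After $\sigma_k$ is drawn, the configuration has density $B_kf_k$ with respect to $\mu_k$. After $t$ steps of the Glauber kernel $P_k$, it has density $B_kP_k^tf_k$. The spectrum of $P_k$ lies in $[0,1]$, so
\[
\cE_{\mu_k}(P_k^tf_k)\le k\max_{0\le\rho\le1}(1-\rho)\rho^{2t}\le n/t .
\]
Apply (i) to $\mu_k$ with $\delta'=e^{-4\Lambda}\delta^2/(2n^2)$ in place of $\delta$, decreasing $c$ as needed. For $t\ge(n/\delta')^{C+1}$, it gives $\E\Var_{\mu_k}(P_k^tf_k)\le2\delta'$. The expected total variation error of stage $k$ is therefore at most
\[
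\E\big[B_k\Var_{\mu_k}(P_k^tf_k)^{1/2}\big]\le e^{2\Lambda}\sqrt{2\delta'}=\delta/n .
\]
Markov kernels contract total variation, so the errors of the stages add. This proves (ii).

For (iii), note that $Z=\prod_k(2B_k)$ and $\mu_k(f_k)=1/B_k$. With probability $1-\delta/3$, every $B_k$ is at most $Cn/\delta$. Since $0\le f_k\le1$, Hoeffding's inequality shows that polynomially many exact samples then estimate all the $\log B_k$ to accuracy $\delta/n$, with probability $1-\delta/3$. By (ii), applied with a polynomially smaller $\delta$, these samples can be generated with total error $\delta/3$. \qed

\newpage
\appendix

\section{Proof of the cavity inequality}
\label{app:cavity}

We expand the effect of the new spin in Hermite polynomials of its couplings. Appendix \ref{app:linear} identifies the linear term, and Appendix \ref{app:nonlinear} bounds all the others. In these two subsections, $C$ depends only on $\Lambda$, and $o_\theta(1)$ denotes a quantity which tends to zero with $\theta$ at a rate depending only on $\Lambda$. We assume $\theta\le1$. Set $T_1=T/\sqrt L$ and $T_2=T/L$, let $\cR$ be the map of Lemma \ref{lem:basic} for $(\nu,T_1)$, and define
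\[
\Phi_r=\cR(\ut^{\otimes r}),\qquad a_r=\E\|\Phi_r\|^2_{\nu,T_1},\qquad r\ge1 .
\]
Each $\Phi_r$ takes values in the symmetric tensors, and $a_1\le\sum_ks_k\E N_\nu^{T_2}(\sigma_k)\le\Lambda a$. Since $|\ut|^2\le4\Lambda$,
\begin{equation}\label{eq:tensor}
|\Phi_r|\le2(4\Lambda)^{r/2},\qquad |\nu_A(\ut^{\otimes r})|^2=\nu_A^{\otimes2}\big(\<\ut,\ut'\>^r\big)\le(4\Lambda)^{r-1}R_A .
\end{equation}
Vertices with $s_k=0$ are omitted from $u$.

\subsection{The linear term}
\label{app:linear}

\begin{lemma}\label{lem:expansion}
We have
\[
\sqrt{\E N_\mu^T(\sigma_0)}\le\Big(\sqrt{\psi(\Gamma)/\Gamma}+o_\theta(1)+CL^{-1/4}\Big)\sqrt{a_1}+\sum_{r\ge2}C^r\sqrt{\frac{a_r}{r!}}+C\sqrt p+\frac6{\sqrt T}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: removing the new spin from the test function.} Let $N'\le1$ be defined like $N_\mu^{T/2}(\sigma_0)$, but using only test functions of $(S\setminus0,\sigma_{S\setminus0})$. Given $F$ with $\|F\|_{\mu,T}\le1$, let $F'$ be its value when $0$ is removed from $S$, and let $f=F-\partial F$.

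The event $\{0\notin S\}$ has probability at least $1/2$ and is independent of $F'-f$. On this event $F=F'$. Therefore
\[
\E_\mu(\partial F')^2\le\E_\mu(F'-f)^2\le2\E_\mu(\partial F)^2\le2/T .
\]
It follows that $\|F-F'\|_{L^2}\le3/\sqrt T$ and $\|F'\|_{\mu,T/2}\le1+3/\sqrt T$. Thus $N_\mu^T(\sigma_0)^{1/2}\le\sqrt{N'}+6/\sqrt T$.

\emph{Step 2: passing to the cavity measure.} Let $z=(Y_k/\sqrt{s_k})_k$, and let $\P_0$ be the law under which $z\sim\normal(0,I)$ and $y\sim\normal(0,\gamma_0)$ are independent. Noting that $|u|^2$ is constant, define
\[
e_z(\sigma)=e^{\<z,u\>-|u|^2/2},\qquad \ell(\sigma)=e^{-(\gamma_0+|u|^2)/2}\cosh(y+\<z,u\>),\qquad\bar\ell=\nu(\ell),\qquad\ell_S=\nu_S(\ell).
\]
Given $\nu$, the pair $(z,y)$ has density $\bar\ell$ with respect to $\P_0$. The marginal of $\mu$ on $\{\pm1\}^V$ is $(\ell/\bar\ell)\nu$. Let $m=\mu(\sigma_0)$ and
\[
\varphi=\frac{1-m^2}2\,\cR\Big(\frac{e_z}{\nu(e_z)}-\frac{e_{-z}}{\nu(e_{-z})}\Big).
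\]
For a test function $F$ which does not involve the vertex $0$,
\[
\Cov_\mu(\sigma_0,F)=\E_\nu[\varphi F]+T_1\E_\nu[\partial\varphi\,\partial F],\qquad
\|F\|^2_{\mu,T/2}=\E_\nu\Big[\frac{\ell_S}{\bar\ell}F^2\Big]+\frac T2\E_\nu\Big[\frac\ell{\bar\ell}(\partial F)^2\Big].
\]
Apply Cauchy--Schwarz, and then average over $(z,y)$ and $\nu$:
\begin{equation}\label{eq:dual}
\E N'\le\E\,\E_\nu\E_0\Big[\frac{\bar\ell^2\varphi^2}{\ell_S}\Big]+\frac{2T_1}{\sqrt L}\,\E\,\E_\nu\E_0\Big[\frac{\bar\ell^2(\partial\varphi)^2}\ell\Big].
\end{equation}

\emph{Step 3: the Hermite expansion.} Write $\bar e_z=e^{\<z,\ub\>-|\ub|^2/2}$. The generating function of the Hermite tensors $\He_r$ gives
\begin{equation}\label{eq:generating}
e_z/\bar e_z=e^{\<z-\ub,\ut\>-|\ut|^2/2}=\sum_{r\ge0}\frac1{r!}\<\He_r(z-\ub),\ut^{\otimes r}\>.
\end{equation}
The map $\cR$ is linear, annihilates constants, and does not depend on $(z,y)$. Hence $\varphi=c_+\cH(z)-c_-\cH(-z)$, where
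\[
\cH(z)=\sum_{r\ge1}\frac1{r!}\<\He_r(z-\ub),\Phi_r\>,\qquad c_\pm=\frac{1-m^2}2\cdot\frac{\bar e_{\pm z}}{\nu(e_{\pm z})}.
\]
The same formula holds for $\partial\varphi$, with $\partial\Phi_r$ in place of $\Phi_r$.

For a symmetric tensor $\Theta$ of order $r\ge1$,
\begin{equation}\label{eq:hyper}
\big\|\<\He_r(\pm z-\ub),\Theta\>\big\|_{L^4(\P_0)}\le C^r\sqrt{r!}\,|\Theta| .
\end{equation}
Indeed, under $z\sim\normal(\pm\ub,I)$ the $L^8$ norm is at most $7^{r/2}\sqrt{r!}\,|\Theta|$ by hypercontractivity, and the density of $\normal(0,I)$ with respect to this law has bounded second moment.

By Jensen's inequality, $c_\pm\le e^{\Lambda/2}$ and $\E_0\bar\ell^8\le C$. Also $\ell,\ell_S\ge e^{-\Lambda/2}$. So the weights $\bar\ell c_\pm/\sqrt{\ell_S}$ and $\bar\ell c_\pm/\sqrt\ell$ are bounded in $L^8(\P_0)$. By H\"older's inequality and \eqref{eq:hyper}, the terms of order $r$ in $\bar\ell\varphi/\sqrt{\ell_S}$ and in $\bar\ell\,\partial\varphi/\sqrt\ell$ have $L^2(\P_0)$ norms at most $C^r|\Phi_r|/\sqrt{r!}$ and $C^r|\partial\Phi_r|/\sqrt{r!}$, respectively. In particular, the square root of the second term of \eqref{eq:dual} is at most $L^{-1/4}\sum_{r\ge1}C^r\sqrt{a_r/r!}$.

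\emph{Step 4: the sharp constant.} Let $\Gamma'=\gamma_0+|\ub|^2$, and consider the event
\[
\mathcal G=\{R_\emptyset\le\theta,\ R_S\le\theta,\ \Gamma'\ge\Gamma-\theta\}.
\]
Its complement has probability at most $p$. By Step 3 and \eqref{eq:tensor}, it contributes at most $Cp$ to the first term of \eqref{eq:dual}.

On $\mathcal G$, equations \eqref{eq:tensor}, \eqref{eq:generating}, and \eqref{eq:hyper} show that $\nu(e_{\pm z})/\bar e_{\pm z}$ and $\nu_S(e_{\pm z})/\bar e_{\pm z}$ are within $C\sqrt\theta$ of $1$ in $L^4(\P_0)$. Put $h=y+\<z,\ub\>$ and $\ell_0=e^{-\Gamma'/2}\cosh h$. As $\theta\to0$, the ratios $\bar\ell/\ell_0$ and $\ell_S/\ell_0$ tend to $1$ and $m-\tanh h$ tends to $0$, uniformly in $\P_0$-probability. The $L^8$ bounds then give
\[
\Big\|\frac{\bar\ell c_\pm}{\sqrt{\ell_S}}-\frac12\sqrt{\ell_0}\,\sech^2h\Big\|_{L^4(\P_0)}=o_\theta(1).
\]
So the term of order one in $\bar\ell\varphi/\sqrt{\ell_S}$ equals $\sqrt{\ell_0}\,\sech^2(h)\<z,\Phi_1\>$, up to an error of $L^2(\P_0)$ norm $o_\theta(1)|\Phi_1|$. We claim that
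\begin{equation}\label{eq:scalar}
\E_0\big[\ell_0\sech^4(h)\,zz^\top\big]\preceq\frac{\psi(\Gamma')}{\Gamma'}\,I .
\end{equation}

Let $\zeta=(z,y/\sqrt{\gamma_0})$ and $w=(\ub,\sqrt{\gamma_0})$, so that $h=\<w,\zeta\>$ and $|w|^2=\Gamma'$. By symmetry, the left side of \eqref{eq:scalar} is a principal submatrix of $\E[\sech^4(h)\zeta\zeta^\top]$ with $\zeta\sim\normal(w,I)$. On $w^\perp$, this matrix has the eigenvalue $\E\sech^4h\le1-\psi(\Gamma')$, and \eqref{eq:linear} applies. Along $w$, it has the eigenvalue $\E[h^2\sech^4h]/\Gamma'$. This is at most $\psi(\Gamma')/\Gamma'$ because $|h|\sech^2h\le|\tanh h|$. The claim follows.

Finally, $\psi(t)/t$ is non-increasing and uniformly continuous on $(0,\Lambda]$. Thus $\psi(\Gamma')/\Gamma'\le\psi(\Gamma)/\Gamma+o_\theta(1)$ on $\mathcal G$. Summing over $r$ with Minkowski's inequality completes the proof.
\end{proof}

\subsection{The nonlinear terms}
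\label{app:nonlinear}

Lemma \ref{lem:basic}(ii) already gives $a_r\le C^ra$. To gain a small factor, we estimate one copy of $\ut$ from $K$ pinned spins and absorb it into the test function.

\begin{lemma}\label{lem:higher}
For $r\ge2$, we have $a_r\le C^r\big[(K^{-1}+L^{-1/2}+K^2\sqrt\theta)\,a+\sqrt p\,\big]$.
\end{lemma}

\begin{proof}
We may assume $b=\sum_ks_k>0$. Let $X=\ut^{\otimes(r-1)}$, and view $\Phi=\Phi_r$ as a linear map from vectors to tensors of order $r-1$. Draw $k_1,\dots,k_K$ independently of each other and of everything else, with $\P(k_j=k)=s_k/b$. Let $A=\{k_1,\dots,k_K\}$ and
\[
\hat u=\frac bK\sum_{j=1}^K\frac{\tilde\sigma_{k_j}}{\sqrt{s_{k_j}}}\,\mathbf e_{k_j},\qquad\tilde\sigma_k=\sigma_k-\nu(\sigma_k),
\]
where $\mathbf e_k$ are the standard basis vectors. Averaging over the indices alone, $\hat u$ has mean $\ut$, and for any fixed linear map $\Theta$,
\begin{equation}\label{eq:sampling}
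\E_{k_1,\dots,k_K}|\Theta\hat u|^2\le|\Theta\ut|^2+\frac{4\Lambda}K|\Theta|^2\le8\Lambda|\Theta|^2 .
\end{equation}
Below, $\E$ averages over $\nu$, $\sigma$, $S$, and the indices. Since $\E_\nu\Phi=0$,
\begin{equation}\label{eq:split}
a_r=\E\<X,\Phi\ut\>=\E\<X-\nu_A(X),\Phi\hat u\>+\E\<\nu_A(X),\Phi\hat u\>.
\end{equation}

Consider the first term. Under $\nu_A$ the vector $\hat u$ is constant, so $\Phi\hat u$ is a test function. The term is therefore at most
\[
\big(\E N^{T_2}_{\nu_A}(X)\big)^{1/2}\big(\E|\Phi\hat u|^2+T_2\,\E|(\partial\Phi)\hat u|^2\big)^{1/2}.
\]
Applying Lemma \ref{lem:basic}(ii) to each coordinate of $X$ gives $\E N^{T_2}_{\nu_A}(X)\le(4\Lambda)^{r-1}r^2a$. On $\{R_S\le\theta\}$, \eqref{eq:tensor} gives
\[
\E_\nu\big[|\Phi\ut|^2\bigm|S,\sigma_S\big]\le\|\nu_S(\ut\ut^\top)\|_\op|\Phi|^2\le2\sqrt{\Lambda\theta}\,|\Phi|^2 .
\]
Off this event, $|\Phi\ut|^2\le C^r$. Combining these bounds with \eqref{eq:sampling} and $T_2/T_1=L^{-1/2}$, the first term of \eqref{eq:split} is at most
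\[
C^r\sqrt a\,\big((\sqrt\theta+K^{-1}+L^{-1/2})a_r+p\big)^{1/2}.
\]

By exchangeability of the indices, the second term of \eqref{eq:split} equals $\E\<g,F\>$, where
\[
g=\tilde\sigma_{k_1}\nu_A(X),\qquad F=b\,\Phi\mathbf e_{k_1}/\sqrt{s_{k_1}} .
\]
Here $\E_\nu F=0$ and $\E\|F\|^2_{\nu,T_2}\le ba_r$. Given $\nu$ and the indices, $g\mathbf 1_{R_A\le\theta}$ is a function of at most $K$ spins, and it is bounded by $C^r\sqrt\theta$ by \eqref{eq:tensor}. By Lemma \ref{lem:basic}(ii), it contributes at most $C^rK\sqrt{\theta a\,a_r}$. The function $g\mathbf 1_{R_A>\theta}$ contributes at most $C^r\sqrt{p\,a_r}$, by Cauchy--Schwarz.

We have reached an inequality of the form $a_r\le B\sqrt{a_r}+B'$, which implies $a_r\le B^2+2B'$. Since $a\le1$ and $p\le3$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cavity}]
Insert Lemma \ref{lem:higher} into Lemma \ref{lem:expansion}, and note that $\sum_rC^r/\sqrt{r!}<\infty$. Given $\omega'>0$, choose $K$ and $L$ large and then $\theta$ small. Using $a_1\le\Lambda a$, we get
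\[
\sqrt{\E N^T_\mu(\sigma_0)}\le\sqrt{a_1\psi(\Gamma)/\Gamma}+\omega'\sqrt a+C\big(p^{1/4}+T^{-1/2}\big).
\]
Square this inequality, with $\omega'$ small in terms of $\omega$ and $\Lambda$, and apply Young's inequality to the cross terms.
\end{proof}

\subsection{Proof of Corollary \ref{cor:decay}}
\label{app:cor}

Take $\theta,K,L$ from Theorem \ref{thm:cavity} with $\omega=\gamma\psi(\gamma)/(4\Lambda)$. They do not depend on $\eps$. We apply the theorem with $v$ as the new vertex, with $\nu$ the posterior after deleting $v$, and with $s_k=s_{vk}$, $\gamma_0=\gamma_v$, and $\Gamma=\Gamma_v$.

We first bound $p$. Let $A\subset V\setminus v$ be $2\eps\Lambda$-light, and suppose $\eta\le\eps\le1/(2\Lambda)$. Apply Proposition \ref{prop:se} to the design with $v$ deleted and $A$ pinned, with weights $s_{vk}$ and accuracy $\eps$. For two independent samples from $\nu_A$, it gives
\begin{equation}\label{eq:overlap}
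\E\big(|\<u,u'\>-(\Gamma_v-\gamma_v)|-C_1\eps\big)_+\le Ce^{-c/\eta},
\end{equation}
where $C,c$ may depend on $\eps$ but $C_1$ does not. By the case $A=\emptyset$ and Jensen's inequality, \eqref{eq:overlap} also holds with $\<u,\ub\>$ or $|\ub|^2$ in place of $\<u,u'\>$. Expanding $\<\ut,\ut'\>$ into four terms, we obtain $\E(R_A-4C_1\eps)_+\le Ce^{-c/\eta}$.

Now fix $\eps$ so that $4C_1\eps\le\theta/2$. Sets of size at most $K$ are $2\eps\Lambda$-light when $\eta$ is small. The random set $S$ is $2\eps\Lambda$-light except with probability $ne^{-c/\eta}$. By Markov's inequality, $p\le Ce^{-c/\eta}$ once $\eta\log n$ is small enough.

Let $a^*(T)\le1/\psi(\gamma)$ be the supremum of $\E N^T_\mu(\sigma_v)/q_v$ over all designs in $\cD(n,\eta)$ and all vertices. The class is closed under deletion and pinning, so $a\le a^*(T/L)$. Proposition \ref{prop:se}(i) also gives $\E N_\nu^{T/L}(\sigma_k)\le(q_k+C\eta)a^*(T/L)$. By \eqref{eq:cavity} and \eqref{eq:contract}, for small $\eta$,
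\[
a^*(T)\le\Big(1-\frac\gamma{2\Lambda}\Big)a^*(T/L)+C\big(e^{-c/\eta}+T^{-1}\big).
\]
Iterate this $\lfloor\log T/(2\log L)\rfloor$ times. The time parameter stays above $\sqrt T$, so the accumulated error is at most $C(e^{-c/\eta}+T^{-1/2})$. The remaining term is at most $CT^{-\alpha}$ for some $\alpha\in(0,1/2]$. \qed

\section{Auxiliary proofs}
\label{app:static}

This appendix proves Proposition \ref{prop:se}. For part (ii), we construct an estimator which follows state evolution with high probability, and show that on average the posterior does no better. We then upgrade the average statement to an exponential one.

\subsection{Proof of Proposition \ref{prop:se}(i)}

The map $q\mapsto(\psi(\gamma_i+\sum_js_{ij}q_j))_i$ preserves $[\psi(\gamma),1]^V$. In the coordinates $\log q_i$, its Jacobian is non-negative, with row sums
\[
\frac{\Gamma_i\psi'(\Gamma_i)}{\psi(\Gamma_i)}\Big(1-\frac{\gamma_i}{\Gamma_i}\Big)\le1-\frac\gamma\Lambda .
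\]
It is therefore a contraction in the supremum norm of these coordinates. So the fixed point is unique, the iteration converges at a uniform geometric rate, and a vector which solves \eqref{eq:se} up to error $\theta$ is within $C\theta$ of the solution. Under each of the listed modifications, the old solution solves the new equations up to error $C\theta$. \qed

\subsection{An estimator which follows state evolution}

\begin{lemma}\label{lem:estimator}
For every $\theta>0$ there are $C,c>0$, depending also on $\theta$, with the following property. For every design in $\cD(n,\eta)$ with $\eta\log n\le c$, there are functions $\hat h_i$ of the data such that, for every $1$-Lipschitz $f$ and every $B\subset V$ with $|B|\le M\le1/\eta$,
\[
\P\Big(\Big|\sum_{i\in B}\big(f(x_i\hat h_i)-\E f(\Gamma_i+\sqrt{\Gamma_i}\,G)\big)\Big|>\theta M\Big)\le Ce^{-cM}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma^0_i=\gamma_i$ and $\Gamma_i^r=\gamma_i+\sum_ks_{ik}\psi(\Gamma_k^{r-1})$. Fix integers $r_0<J$. If $\eta\log n$ is small, a random coloring and a union bound give a map $\mathrm{col}:V\to[J]$ whose color classes are all $2\Lambda/J$-light. For $Q\subset[J]$ and $\mathrm{col}(i)\notin Q$, put $Q'=Q\cup\{\mathrm{col}(i)\}$ and define
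\[
h_i^{0,Q}=y_i,\qquad h_i^{r,Q}=y_i+\sum_{k:\,\mathrm{col}(k)\notin Q'}Y_{ik}\tanh\big(h_k^{r-1,Q'}\big).
\]
These fields use only data among the vertices with colors outside $Q$.

Let $r+|Q|\le r_0$, and let $w_i\in[0,1/M]$ be deterministic with $\sum_iw_i\le\Lambda$. We claim that, except with probability $Ce^{-cM}$,
\begin{equation}\label{eq:induction}
\Big|\sum_{i:\,\mathrm{col}(i)\notin Q}w_i\big(f(x_ih_i^{r,Q})-\E f(\Gamma^r_i+\sqrt{\Gamma^r_i}\,G)\big)\Big|\le\frac{C_r}J .
\end{equation}
Here $C,c$ may depend on $r_0$ and $J$, while $C_r$ may depend on $r_0$ but not on $J$.

We use induction on $r$. Fix a color outside $Q$, and condition on $x$ and on the data among the vertices with colors outside the corresponding $Q'$. The variables $x_ih_i^{r,Q}$ of this color are then independent Gaussians, with means and variances
\[
\gamma_i+\sum_ks_{ik}\tanh(x_kh_k^{r-1,Q'}),\qquad\gamma_i+\sum_ks_{ik}\tanh^2(x_kh_k^{r-1,Q'}).
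\]
The sums run over $\mathrm{col}(k)\notin Q'$ and are empty if $r=0$. The means lie in $[-\Lambda,\Lambda]$ and the variances in $[\gamma,\Lambda]$. On this range, the Gaussian expectation of $f$ is Lipschitz in both parameters.

Apply the induction hypothesis with the weights $s_{ik}\le1/M$. For each $i$, both parameters are within $(C_{r-1}+2\Lambda r_0)/J$ of $\Gamma_i^r$, except with probability $Ce^{-cM}$. By Markov's inequality, the exceptional vertices have total weight at most $1/J$, except with probability $Ce^{-cM}$. Since $\sum_iw_i^2\le\Lambda/M$, Gaussian concentration puts the sum over each color within $1/J^2$ of its conditional mean, again except with probability $Ce^{-cM}$. This proves \eqref{eq:induction}.

To conclude, take $\hat h_i=h_i^{r_0,\emptyset}$ and $w=\mathbf 1_B/M$. Choose $r_0$ so that $\Gamma^{r_0}$ is uniformly close to $\Gamma$, and then choose $J$ large.
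\end{proof}

\subsection{A lower bound on the entropy of one spin}

\begin{lemma}\label{lem:converse}
As $\eta\to0$, uniformly over $n$, designs in $\cD(n,\eta)$, and vertices $v$,
\[
\E[\mu(\sigma_v)^2]\le q_v+o(1),\qquad H(x_v\mid Y,y)\ge\sh(\Gamma_v)-o(1).
\]
\end{lemma}

\begin{proof}
Let $\beta=\limsup_{\eta\to0}\sup\E[\mu(\sigma_v)^2]/q_v\le1/\psi(\gamma)$. Fix $v$, and let $\nu$ be the posterior after deleting $v$. We use the notation $u,z,e_z,\P_0$ of Appendix \ref{app:cavity}, with $s_k=s_{vk}$. If all the $s_k$ vanish, both bounds are equalities without error terms.

Otherwise, draw $k_1,\dots,k_K$ independently with probabilities proportional to $s_k$. For each $k$, the chain rule gives $\sum_{j\le K}I(x_k;x_{k_j}\mid x_{k_1},\dots,x_{k_{j-1}})\le\log2$ under $\nu$. By Pinsker's inequality, the squared covariance of two signs is at most twice their mutual information. Hence there is a deterministic set $A$, with $|A|<K$, such that $\Sigma=\Cov_{\nu_A}(u)$ satisfies $\E|\Sigma|^2\le2\Lambda^2/K$.

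Let $w=\nu_A(u)$. By Gaussian integration and Jensen's inequality,
\[
\E_0\big(\nu_A(e_z)-e^{\<z,w\>-|w|^2/2}\big)^2\le\nu_A^{\otimes2}\big(e^{\<u,u'\>}\big)-e^{|w|^2}\le e^\Lambda\big(|\Sigma|^2+2\Lambda|\Sigma|\big)^{1/2}.
\]
Condition on $x_A$ and on the data not involving $v$. The display shows that the law of $(x_v,y_v,z)$ is close to the law in which $z\sim\normal(x_vw,I)$. The expected total variation distance is $o_K(1)$, meaning that it tends to zero uniformly as $K\to\infty$. The latter law is a Gaussian channel with signal-to-noise ratio $\gamma_v+|w|^2$.

The Bayes risk and the conditional entropy of a sign are uniformly continuous in total variation, and revealing $x_A$ can only decrease them. By concavity of $\psi$ and convexity of $\sh$,
\begin{equation}\label{eq:one-step}
\E[\mu(\sigma_v)^2]\le\psi(\gamma_v+\E|w|^2)+o_K(1),\qquad H(x_v\mid Y,y)\ge\sh(\gamma_v+\E|w|^2)-o_K(1).
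\end{equation}
Apply the definition of $\beta$ and Proposition \ref{prop:se}(i) to the design with $v$ deleted and $A$ pinned. For fixed $K$, this gives $\E|w|^2\le\beta(\Gamma_v-\gamma_v)+o(1)$ as $\eta\to0$.

Suppose $\beta>1$. By concavity, $\psi(\gamma_v+\beta(\Gamma_v-\gamma_v))\le q_v(\beta-(\beta-1)\gamma/\Lambda)$. Letting $\eta\to0$ and then $K\to\infty$ in \eqref{eq:one-step} yields $\beta\le\beta-(\beta-1)\gamma/\Lambda$, a contradiction. So $\beta\le1$, and both claims follow from \eqref{eq:one-step}.
\end{proof}

\subsection{From Shannon entropy to R\'enyi entropy}

Write $\mu(x_B)$ for the posterior probability that $\sigma_B=x_B$. Let $H_t(B)$ be the conditional entropy of $x_B$ when all $s_{ij}$ and $\gamma_i$ are multiplied by $t$.

\begin{lemma}\label{lem:renyi}
For every design, every $B\subset V$, and every $\kappa>0$, we have $\E[\mu(x_B)^\kappa]\le e^{-\kappa H_{1+\kappa}(B)}$.
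\end{lemma}

\begin{proof}
Let $\chi(x)=((\sqrt{s_{ij}}\,x_ix_j)_{i<j},(\sqrt{\gamma_i}\,x_i)_i)$. The data at level $t$ are equivalent to $X_t=t\chi(x)+\mathsf B_t$, where $\mathsf B$ is a standard Brownian motion. The posterior is proportional to $e^{\<X_t,\chi(\sigma)\>}$. Let $\phi=\log\mu(x_B)$, viewed for fixed $x$ as a function of $X_t$, and define
\[
\Xi(\kappa,t)=\frac1\kappa\log\E e^{\kappa\phi},\qquad \mathcal I(\kappa,t)=\frac{\E[e^{\kappa\phi}|\nabla\phi|^2]}{\E e^{\kappa\phi}} .
\]
We have $\E e^{\kappa\phi}=\sum_\tau\E[p_t(\tau)^{1+\kappa}]$, where $p_t(\tau)=\P(x_B=\tau\mid X_t)$. Each $p_t(\tau)$ is a martingale with quadratic variation $|\nabla p_t(\tau)|^2\,dt$. It\^o's formula gives $\partial_t\Xi=(1+\kappa)\mathcal I/2$.

The change of variables $\sigma_i\mapsto x_i\sigma_i$ shows that the law of $(\phi,|\nabla\phi|)$ given $x$ does not depend on $x$. We may therefore fix $x$ and apply the Gaussian logarithmic Sobolev inequality to $X_t$:
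\[
\partial_\kappa\Xi=\frac{\mathrm{Ent}(e^{\kappa\phi})}{\kappa^2\,\E e^{\kappa\phi}}\le\frac t2\,\mathcal I=\frac t{1+\kappa}\,\partial_t\Xi .
\]
Thus $\rho\mapsto\Xi(\rho,(1+\kappa)/(1+\rho))$ is non-increasing on $(0,\kappa]$. Its limit at $\rho=0$ is $-H_{1+\kappa}(B)$, and its value at $\rho=\kappa$ is $\Xi(\kappa,1)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:se}(ii)}

By the Nishimori identity, we may replace $\sigma'$ by $x$. Let $\kappa\in(0,\theta/2]$ be a small constant, let $M=\kappa/\eta$, and fix $B$ with $|B|\le M$. Call an event \emph{negligible} if its probability is at most $Ce^{-c/\eta}$, with constants depending also on $\kappa$ and $\theta$. Below, $C_2$ depends only on $\gamma$ and $\Lambda$.

Expand $H_{1+\kappa}(B)$ by the chain rule. Each term is the entropy of one spin in a design obtained by scaling by $1+\kappa$ and pinning a $2\kappa$-light set. Lemma \ref{lem:converse} and Proposition \ref{prop:se}(i), with $2\Lambda$ in place of $\Lambda$, give for small $\eta$
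\[
H_{1+\kappa}(B)\ge\sum_{i\in B}\sh(\Gamma_i)-C_2\kappa M .
\]
By Lemma \ref{lem:renyi} and Markov's inequality, $\log\mu(x_B)\le-H_{1+\kappa}(B)+\kappa M$ except with probability $e^{-\kappa^2M}$.

Take $\hat h$ from Lemma \ref{lem:estimator} with accuracy $\kappa$, and let $\pi$ be the product measure with means $\tanh\hat h_i$. Apply that lemma to $f(t)=\frac12\log(1+e^{-2t})$. It gives $\log\pi(x_B)\ge-\sum_{i\in B}\sh(\Gamma_i)-2\kappa M$ off a negligible event. So, off a negligible event,
\begin{equation}\label{eq:domination}
\mu(x_B)\le e^{(C_2+3)\kappa M}\pi(x_B).
\end{equation}
Both $\mu$ and $\pi$ are functions of the data. By the Nishimori identity, \eqref{eq:domination} also holds for $\sigma_B$ off a negligible event.

Now condition on $x$ and the data. By Hoeffding's inequality, the set of $\sigma_B$ with
\[
\Big|\sum_{i\in B}x_i(\sigma_i-\tanh\hat h_i)\Big|>\theta M
\]
has $\pi$-measure at most $2e^{-\theta^2M/2}$. Choose $\kappa$ so that $(C_2+3)\kappa\le\theta^2/4$. The part of this set on which \eqref{eq:domination} holds then has $\mu$-measure at most $2e^{-\theta^2M/4}$. Together with Lemma \ref{lem:estimator} for $f=\tanh$, this shows that, off a negligible event,
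\[
\Big|\sum_{i\in B}(x_i\sigma_i-q_i)\Big|\le2\theta M .
\]

Finally, choose $B$ at random, including each $i$ independently with probability $w_iM/(2\Lambda)\le1$. By Bernstein's inequality, off a negligible event we have $|B|\le M$, and the last sum is within $\theta M$ of $\frac M{2\Lambda}\sum_iw_i(x_i\sigma_i-q_i)$. Hence $|\sum_iw_i(x_i\sigma_i-q_i)|\le6\Lambda\theta$ off a negligible event. Rescaling $\theta$ completes the proof. \qed

\end{document}
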